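\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{pro}{Proposition}
\renewcommand{\thepro}{\Alph{p>
\end{document}
```

Please disregard the fragment above; the complete paper follows.

```latex
\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}{Proposition}
\renewcommand{\thepro}{\Alph{pro}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\won}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Phase transitions in one dimension]{Existence and absence of phase transitions in one-dimensional ferromagnets and long-range percolation}
\author{Claude}
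\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which nonincreasing summable couplings $J$ produce a phase transition in the one-dimensional Ising, Potts and long-range percolation models. There is a transition iff
$\ga:=\liminf_m(\ln m)^{-1}\sum_n\min\{n,m\}J(n)$
is positive or, equivalently, iff an associated random exchange process is transient at some temperature. For monotone couplings this settles a problem which goes back to Kac and Thompson. We also show that strong nearest-neighbor bonds can create order at inverse temperature $\beta$ iff $\beta\ga>1$, and that the percolation density jumps at the transition whenever $0<\ga<\infty$.
\end{abstract}
\maketitle

\section{Introduction}
A ferromagnetic chain can order at low temperature only if its couplings decay slowly. It is an old problem to say exactly how slowly. Let $J(n)\ge0$ be the coupling between two sites of $\Z$ at distance $n$, where $\sum_nJ(n)<\infty$. In 1969 Kac and Thompson \cite{KT69} proposed $\sum_nnJ(n)=\infty$ as a necessary and sufficient condition for a phase transition of the Ising chain. In the same year Dyson \cite{Dys69b} showed that this condition is not sufficient. The question has since been answered for all power laws. However, we are not aware of a correct replacement for the Kac--Thompson condition, even within the class of nonincreasing couplings studied in \cite{Dys69a}.

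This article provides one for that class. Put
\begin{equation}\label{gam}
\Phi(m):=\sum_{n\ge1}\min\{n,m\}J(n),\qquad \ga:=\liminf_{m\to\infty}\frac{\Phi(m)}{\ln m}\in[0,\infty].
\end{equation}
We prove that for every nonincreasing $J$ the Ising model, the Potts models and long-range percolation
\begin{equation}\label{crit}
\text{have a phase transition\qquad iff}\qquad \ga>0,
\end{equation}
see Theorem \ref{main}. The value of $\ga$ has a meaning as well. Order can be achieved at inverse temperature $\beta$ by strengthening the nearest-neighbor bonds iff $\beta\ga>1$, see Theorem \ref{sharp}. Moreover, a positive percolation density $\theta$ always satisfies $\beta\ga\theta^2\ge1$, see Theorem \ref{jump}.

We begin with the models and with what is known about them. (Formal definitions are given in Section \ref{pre}.)

{\bf Ising and Potts chains.} Each site of $\Z$ carries one of $q\ge2$ colors. Two sites at distance $n$ with different colors contribute a factor $e^{-\beta J(n)}$ to the weight of a configuration. The case $q=2$ is the Ising model.

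Ruelle \cite{Rue68} showed that there is no transition if $\sum_{n\le m}nJ(n)$ is bounded. Boundedness was weakened to $o(\ln\ln m)$ by Dyson \cite{Dys69b} and to $o(\sqrt{\ln m})$ by Rogers and Thompson \cite{RT81}. Berbee \cite{Ber89} proved uniqueness of the Gibbs measure when a series of the type (\ref{ser}) below diverges. Thus the necessity of $\ga>0$ in (\ref{crit}) is essentially known, and the issue is its sufficiency.

In that direction, Dyson \cite{Dys69a} established a transition for nonincreasing $J$ with $\sum_n\ln\ln(n+4)/(n^3J(n))<\infty$. Fr\"ohlich and Spencer \cite{FS82} did so for $J(n)=n^{-2}$. Imbrie and Newman \cite{IN88} obtained order for all $q$ if
\begin{equation}\label{old1}
\beta\liminf_{n\to\infty}n^2J(n)>1
\end{equation}
and the nearest-neighbor coupling is large; see \cite{DGT24} for a short proof. For monotone $J$ each of these results requires $n^2J(n)$ to stay away from $0$.

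{\bf Long-range percolation.} Here the bonds $\{x,y\}$ are open independently with probabilities $1-e^{-\beta J(|x-y|)}$, and $\theta$ is the probability that the open cluster of $0$ is infinite. Newman and Schulman \cite{NS86} proved that $\theta>0$ under (\ref{old1}) if nearest-neighbor bonds are open with probability close to 1. Aizenman and Newman \cite{AN86} showed that
\begin{equation}\label{old2}
\theta>0\quad\text{implies}\quad \beta\theta^2\limsup_{n\to\infty}n^2J(n)\ge1.
\end{equation}
This is the percolation form of the discontinuity predicted by Thouless \cite{Tho69}. It was carried over to Ising and Potts models in \cite{ACCN88}.

Conditions (\ref{old1}) and (\ref{old2}) match only if $n^2J(n)$ converges. They say nothing if $n^2J(n)$ oscillates between $0$ and $\infty$. The number $\ga$ always lies between the lower and the upper limit of $n^2J(n)$, and our results show that for monotone $J$ it can replace both.

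{\bf Random exchange processes.} Let $(W_n)_{n\ge1}$ be i.i.d.\ and $\N_0$-valued with $P[W_1=0]>0$. The random exchange process is the Markov chain given by $R_0:=0$ and
\begin{equation}\label{rep}
R_n:=\max\{R_{n-1}-1,W_n\},\qquad n\ge1.
\end{equation}
Its Green function was found by Kesten, see the appendix to \cite{Lam70}, and by Kellerer \cite{Kel06}.

\begin{pro}\label{kk}{\bf (Kesten, Kellerer)}
For all $n\ge0$,
\[P[R_n=0]=\prod_{m=0}^{n-1}P[W_1\le m].\]
Hence $0$ is transient iff these products are summable in $n$.
\end{pro}
\begin{proof}
By (\ref{rep}), $R_n=0$ iff $W_x\le n-x$ for $x=1,\dots,n$. These $n$ events are independent.
\end{proof}

We take our approach from Zerner \cite{Zer18}. He classifies autoregressive processes, which are sums of many heavy-tailed contributions, by retaining only the largest contribution. This leads to a random exchange process, and he shows that the series in Proposition \ref{kk} still decides the original problem. The same reduction suggests (\ref{crit}) by the following heuristic steps.

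{\em Step 1.} Of all open bonds leading from $x$ to the right retain only the longest, of length $W_x$, and let it connect all the sites beneath it. Then $R_n$ is the distance by which the bonds starting in $[1,n]$ overshoot $n$, and $P[R_n=0]=e^{-\beta\Phi(n)}$. So the resulting graph on $\N$ breaks into finite pieces iff the series
\begin{equation}\label{ser}
\sum_{n\ge0}\prod_{m=0}^nP[W_1\le m]=\sum_{n\ge1}e^{-\beta\Phi(n)}
\end{equation}
diverges.

{\em Step 2.} This series converges if $\beta\ga>1$ and diverges if $\beta\ga<1$.

{\em Step 3.} A long bond is of use only if both its ends lie in large clusters. Discarding the other long bonds should replace $\beta$ by $\beta\theta^2$.

{\em Step 4.} In the Potts chain a droplet of length $n$ has weight $P[R_n=0]^2$, that is, one return probability for each of its two walls. Suppose that the weight of {\em every} configuration were bounded by a product of such return probabilities, one for each wall. Then one could hope to control a Peierls sum by powers of the series (\ref{ser}), and transience of $R$ would give order.

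The product bound asked for in Step 4 is Lemma \ref{energy}. It is our main new estimate.

\begin{remark}
The remaining ingredients are adapted from earlier work. The multiscale contours and the halving argument of Lemma \ref{entropy} go back to \cite{FS82}. We extract contours by deleting isolated islands, as in \cite{Gac86} and \cite{DRS12}. A different way of attaching lengths to walls appears in \cite{CFMP05}. Step 3 is the idea behind (\ref{old2}), and we implement it by the splitting method of \cite{BK85}.
\end{remark}

\begin{remark}
Monotonicity of $J$ is used only to prove the existence of order, in Lemmas \ref{energy} and \ref{core}. We do not know whether $\ga>0$ suffices without it. The jump of the order parameter is proved here for percolation only.
\end{remark}

Section \ref{pre} contains the definitions and a two-sided version of Step 1. Section \ref{arb} treats the absence of order for arbitrary couplings. Section \ref{mon} proves the criterion for nonincreasing couplings and applies it to step functions. Two auxiliary bounds are deferred to the appendix.

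\section{Preliminaries}\label{pre}

\subsection{Notation}
Throughout, $J:\N\to[0,\infty)$ is summable. For $m\in\N_0$ let
\[T(m):=\sum_{n>m}J(n),\qquad S(m):=\sum_{n\le m}nJ(n).\]
Then $\Phi(m)=S(m)+mT(m)=\sum_{k=0}^{m-1}T(k)$. A {\em bond} is a set $\{x,y\}$ of two distinct integers, and $|x-y|$ is its length. We write $c_1,c_2,\ldots$ for positive finite constants.

\subsection{The models}
For $\beta>0$ and $\kappa\ge0$ put
\[K(n):=\beta J(n)+\kappa\won_{\{n=1\}}.\]
Thus $\kappa$ is an additional nearest-neighbor coupling. Declare the bonds open independently with probabilities $1-e^{-K(|x-y|)}$, and let $\theta_1(\beta,\kappa)$ be the probability that $0$ lies in an infinite open cluster.

For an integer $q\ge2$ a {\em configuration} is a map $\si:\Z\to\Z/q\Z$ with finite support. Let $\mu_L$ be the probability measure on the configurations supported in $[-L,L]$ with weights proportional to
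\[\exp\Big(-\sum_{x<y}K(y-x)\won_{\{\si_x\ne\si_y\}}\Big).\]
The spontaneous magnetization is
\[\theta_q(\beta,\kappa):=\lim_{L\to\infty}\frac{q\,\mu_L[\si_0=0]-1}{q-1}.\]
(For $q=2$ this is the usual Ising model at inverse temperature $\beta/2$.) We use the following standard consequences of the random-cluster representation, see \cite{ACCN88}. The limit exists, and
\begin{equation}\label{fk}
\theta_q\text{ is nondecreasing in each $K(n)$ and nonincreasing in $q\in\N$.}
\end{equation}
Comparison with a branching process gives $\theta_1(\beta,0)=0$ if $2\beta T(0)<1$. We therefore say that there is a {\em phase transition} iff $\theta_q(\beta,0)>0$ for some $\beta<\infty$.

\subsection{Isolated intervals}
We need Step 1 on $\Z$ rather than $\N$, and for finite sets in place of bonds. Let $\mathcal O$ be a countable set of {\em objects} on which $\Z$ acts by translations. Each $o\in\mathcal O$ has a weight $w(o)\in[0,\infty)$ and a nonempty set $e(o)\subset\Z$ with at most $c_1$ elements. We assume that $w(o+x)=w(o)$ and $e(o+x)=e(o)+x$. The objects, and with them their sets, are {\em active} independently with probabilities $1-e^{-w(o)}$. Clusters are formed by joining any two sites which lie in a common active set. Put
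\begin{equation}\label{psi}
\Psi(m):=\sum_{o:\,\min e(o)=0}w(o)\min\{\diam e(o),m\}.
\end{equation}

\begin{lemma}\label{iso}
If $\liminf_m\Psi(m)/\ln m<1$ then a.s.\ all clusters are finite.
\end{lemma}
\begin{proof}
Let $W_x$ be the largest diameter of an active set with minimum $x$, and $W_x:=0$ if there is none. These variables are i.i.d.\ with $P[W_x\le m]=e^{-t(m)}$, where $t(m):=\Psi(m+1)-\Psi(m)$ is finite and decreases to $0$. By Proposition \ref{kk} the process (\ref{rep}) satisfies $u(n):=P[R_n=0]=e^{-\Psi(n)}$.

By assumption there is $\la\in(0,1)$ such that $n^\la u(n)$ is unbounded. Hence there are infinitely many $L\ge2$ with
\begin{equation}\label{rec}
n^\la u(n)\le L^\la u(L)\qquad\text{for all }1\le n\le L.
\end{equation}
Fix such an $L$. Taking $n=L-1$ gives $t(L)\le t(L-1)\le 2/L$. Therefore $u(n)\ge e^{-2}u(L)$ for $L\le n\le2L$. Since $u(n+1)\ge u(n)u(1)$, (\ref{rec}) also gives
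\[\sum_{n=0}^{L-1}u(n)\le\frac1{u(1)}\sum_{n=1}^Lu(n)\le\frac{Lu(L)}{u(1)(1-\la)}.\]
Let $A^+$ be the event that $R_b=0$ for some $b\in(L,2L]$. The Markov property at the first such $b$ yields
\[e^{-2}Lu(L)\le\sum_{n=L+1}^{2L}u(n)\le P[A^+]\sum_{n=0}^{L-1}u(n).\]
Thus $P[A^+]\ge c_2:=e^{-2}u(1)(1-\la)$.

On $A^+$ there is $b\in(L,2L]$ such that no active set with minimum in $[1,b]$ extends beyond $b$. Let $A^-$ be the mirror image of this event: there is $a\in[-2L,-L)$ such that no active set with maximum in $[a,-1]$ extends below $a$. Replacing $\min e(o)$ by $\max e(o)$ in (\ref{psi}) does not change $\Psi$, so $P[A^-]\ge c_2$ as well.

Finally, let $A^0$ be the event that no active set $e$ with $\min e\le0\le\max e$ and $\diam e>L$ meets $[-2L,2L]$. At most $c_1(4L+1)$ translates of a given set meet this interval. Hence
\[P[A^0]\ge\exp(-c_1(4L+1)t(L))\ge e^{-10c_1}.\]

The three events depend on disjoint families of objects and are thus independent. If all of them occur then no active set meets both $[a,b]$ and its complement. So with probability at least $c_2^2e^{-10c_1}$ all clusters meeting $[-L,L]$ are finite. Letting $L\to\infty$ along (\ref{rec}) shows that with positive probability all clusters are finite. By ergodicity this probability is 1.
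\end{proof}

\section{Arbitrary couplings}\label{arb}

\begin{theorem}{\bf (Lower bound on the percolation density)}\label{jump}
Let $J$ be summable, $\beta>0$ and $\kappa\ge0$. If $\theta_1(\beta,\kappa)>0$ then
\[\beta\ga\,\theta_1(\beta,\kappa)^2\ge1.\]
\end{theorem}
\begin{proof}
Replacing $J$ by $K$ replaces $\ga$ by $\beta\ga$. So we may take $\beta=1$ and $\kappa=0$. Write $\theta:=\theta_1(1,0)$ and suppose that $\theta>0$ and $\ga\theta^2<1$.

Let $\vartheta_r$ be the probability that an open self-avoiding path of $r$ bonds starts at $0$. A.s.\ every site has finitely many open bonds, so $\vartheta_r\searrow\theta$. Fix $r\in\N$ and $\eps\in(0,1/2)$ such that
\begin{equation}\label{choice}
\ga(\vartheta_r^2+10\eps)<1-\eps.
\end{equation}
Put $a:=\sum_{i=0}^{2r-1}(2T(0))^i\ge1$ and choose $\ell\in\N$ with $2aT(\ell)\le\eps$. Call a bond {\em short} if its length is at most $\ell$, and {\em long} otherwise. We introduce three types of objects $o$. Each has a set $e(o)$ and an increasing event $A_o$ which depends on finitely many bonds.
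\begin{enumerate}
\item[(i)] The object is a short bond $\{x,y\}$. We put $e(o):=\{x,y\}$, and $A_o$ is the event that the bond is open.
\item[(ii)] The object is a long bond $\{x,y\}$. The set $e(o)$ consists of the sites within distance $r\ell$ of $x$ or $y$. The event $A_o$ requires the bond to be open. It also requires two bond-disjoint open self-avoiding paths of $r$ short bonds each, one starting at $x$ and one at $y$.
\item[(iii)] The object is a directed self-avoiding path which begins and ends with a long bond, has two or three long bonds in total, and has fewer than $2r$ short bonds between consecutive long ones. The set $e(o)$ consists of its two endpoints, and $A_o$ is the event that the path is open.
\end{enumerate}
Define $w(o)$ by $1-e^{-w(o)}=P[A_o]$.

We first bound the function $\Psi$ of (\ref{psi}). Type (i) contributes at most $S(\ell)$. For the other types $P[A_o]\le T(\ell)\le\eps$ and hence $w(o)\le P[A_o]/(1-\eps)$.

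A bond of type (ii) and length $n$ has $\diam e(o)=n+2r\ell$. By the BK inequality, which is a special case of Lemma \ref{bk}, it satisfies $P[A_o]\le\vartheta_r^2J(n)$.

For type (iii) we may sum over the paths starting at $0$, since these represent each translation class once. Here $P[A_o]$ is at most the product of the couplings along the path. Moreover, $\min\{\diam e(o),m\}$ is at most $4r\ell$ plus the sum of $\min\{n,m\}$ over the lengths $n$ of the long bonds. Summation over a stretch of short bonds gives a factor of at most $a$. Summation over a long bond gives $2T(\ell)$, or at most $2\Phi(m)$ if that bond carries the factor $\min\{n,m\}$. So the sum of $P[A_o]\min\{\diam e(o),m\}$ over these paths is at most
\[c_3+2\Phi(m)\sum_{j=2}^3j\,(2aT(\ell))^{j-1}\le c_3+10\eps\Phi(m).\]
Altogether,
\[\Psi(m)\le c_4+\frac{\vartheta_r^2+10\eps}{1-\eps}\,\Phi(m).\]
By (\ref{choice}) and Lemma \ref{iso}, a.s.\ all clusters formed by independently activated objects are finite.

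Now consider an infinite open self-avoiding path in the original model. Call two consecutive long bonds on it {\em linked} if fewer than $2r$ short bonds lie between them. Split every maximal chain of at least two linked bonds into consecutive groups of two or three. Each group spans a subpath, which is an object of type (iii).

To every unlinked long bond attach the $r$ short bonds before it and the $r$ short bonds after it. This can fail only for the first long bond of the path, in which case we discard the path up to and including that bond. The resulting subpaths witness objects of type (ii). They do not overlap, because an unlinked bond is separated from its long neighbors by at least $2r$ short bonds. Each remaining short bond is an object of type (i).

We have cut the path into consecutive bond-disjoint pieces. The $i$-th piece forces an event $A_{o_i}$, the objects $o_i$ are distinct, and $e(o_i)$ contains both ends of the piece.

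Let $F_n$ be the event that there are distinct objects $o_1,\dots,o_k$, for some $k$, whose events occur disjointly and which satisfy
\[0\in e(o_1),\qquad e(o_i)\cap e(o_{i+1})\ne\emptyset\ \text{ for }i<k,\qquad e(o_k)\not\subset[-n,n].\]
We have shown that some translate of $\bigcap_nF_n$ occurs whenever the cluster of $0$ is infinite. Since $\theta>0$, it follows that $\inf_nP[F_n]>0$. On the other hand, by Lemma \ref{bk}, $P[F_n]$ is at most the probability that independently activated objects connect $0$ to the complement of $[-n,n]$. This tends to $0$, a contradiction.
\end{proof}

\section{Nonincreasing couplings}\label{mon}

\begin{theorem}{\bf (Existence of a phase transition)}\label{main}
Let $J$ be nonincreasing and summable and let $q\in\N$. The following are equivalent.
\begin{align}
\tag{PT}&\theta_q(\beta,0)>0\text{ for some }\beta<\infty.\\
\tag{RT}&\sum_{n\ge0}\prod_{m=0}^ne^{-\beta T(m)}<\infty\text{ for some }\beta<\infty.\\
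\tag{LG}&\ga>0.
\end{align}
If $0<\ga<\infty$ then the percolation density is discontinuous at its critical point $\beta_c:=\inf\{\beta:\theta_1(\beta,0)>0\}$, and $\theta_1(\beta_c,0)\ge(\beta_c\ga)^{-1/2}$.
\end{theorem}

We shall deduce this from the following more precise statement.

\begin{theorem}{\bf (Critical constant)}\label{sharp}
Let $J$ be nonincreasing and summable, $q\in\N$ and $\beta>0$. The following are equivalent.
\begin{align}
\tag{K0}&\theta_q(\beta,\kappa)>0\text{ for some }\kappa<\infty.\\
\tag{K1}&\theta_q(\beta,\kappa)\to1\text{ as }\kappa\to\infty.\\
\tag{CC}&\beta\ga>1.
\end{align}
\end{theorem}

To prepare the proof let $q\ge2$ and let $J$ be nonincreasing. For a configuration $\si$ put
\[h_n:=\#\{x:\si_x\ne\si_{x+n}\},\qquad H(\si):=\sum_{n\ge1}J(n)h_n.\]
A point $f\in\Z+\frac12$ is a {\em wall} of $\si$ if its {\em charge} $\si_{f+1/2}-\si_{f-1/2}$ is nonzero. The set of walls is denoted by $\Gamma(\si)$. The walls cut $\Z$ into {\em runs}, the maximal intervals of constant color. The length of a run is its number of sites.

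For real $s\ge0$ list from left to right the runs of length greater than $s$, including the infinite ones. Let $O(s)$ be the number of color changes in this list. The function $O$ is nonincreasing and constant on each interval $[j,j+1)$, $j\in\N_0$. It starts at $O(0)=r:=|\Gamma(\si)|$ and eventually vanishes. Hence there are $m_1,\dots,m_r\in\N$ such that
\begin{equation}\label{life}
O(s)=\#\{i:m_i>s\}\qquad\text{for all }s\ge0.
\end{equation}
We call them the {\em lifetimes} of $\si$.

\begin{lemma}{\bf (Product bound)}\label{energy}
For every configuration $\si$ and every $\delta\in(0,1)$,
\[H(\si)\ge(1-\delta)\sum_{i=1}^r\Phi\big(\lfloor\delta m_i/4\rfloor\big).\]
Equivalently, $e^{-\beta H(\si)}\le\prod_{i=1}^rP[R_{\lfloor\delta m_i/4\rfloor}=0]^{1-\delta}$ for the process $R$ of Step 1.
\end{lemma}
\begin{proof}
A run of length at least $n$ meets every residue class modulo $n$. So the color changes at least $O(n-1)$ times along each class, and $h_n\ge n\,\#\{i:m_i\ge n\}$. Therefore
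\begin{equation}\label{e1}
H(\si)\ge\sum_{i=1}^rS(m_i).
\end{equation}
To account for the bonds which are longer than the lifetimes we show that
\begin{equation}\label{flat}
N\sum_{i=1}^r\min\{m_i,N\}\le4\sum_{n=1}^Nh_n\qquad\text{for all }N\in\N.
\end{equation}
For a color $c$ let $\chi(x):=\won_{\{\si_x=c\}}$ and $h_n^c:=\sum_x|\chi(x+n)-\chi(x)|$. Let $O^c(s)$ be the number of changes of $\chi$ along the list of runs of $\si$ of length greater than $s$. Every color change involves two colors, so
\begin{equation}\label{col}
\sum_ch_n^c=2h_n,\qquad\sum_cO^c(s)=2O(s).
\end{equation}
Put $g(x):=\frac1N\sum_{n=1}^N\chi(x+n)$ and $\chi_t:=\won_{\{g>t\}}$ for $t\in(0,1)$. Let $V_t$ be the number of $x$ with $\chi_t(x)\ne\chi_t(x+1)$, and $D_t$ the number of $x$ with $\chi_t(x)\ne\chi(x)$. Then
\begin{equation}\label{coarea}
\begin{split}
\int_0^1V_t\,dt&=\sum_x|g(x+1)-g(x)|=\frac{h_N^c}N,\\
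\int_0^1D_t\,dt&=\sum_x|g(x)-\chi(x)|\le\frac1N\sum_{n=1}^Nh_n^c.
\end{split}
\end{equation}
Call a run of $\si$ {\em lost} if $\chi_t\ne\chi$ at all of its sites. Every other run contains a site where $\chi_t=\chi$. Hence $\chi$ changes at most $V_t$ times along the runs which are not lost. Inserting a lost run into a list adds at most two changes. Thus
\[O^c(s)\le V_t+2\,\#\{\text{lost runs of length greater than }s\}.\]
The lost runs have total length at most $D_t$, so $\sum_{s=0}^{N-1}O^c(s)\le NV_t+2D_t$. We integrate over $t$, sum over $c$, and use (\ref{life}), (\ref{col}) and (\ref{coarea}) to obtain
\[\sum_{i=1}^r\min\{m_i,N\}=\sum_{s=0}^{N-1}O(s)\le h_N+\frac2N\sum_{n=1}^Nh_n.\]
Averaging $h_N\le h_n+h_{N-n}$ over $1\le n\le N$, with $h_0=0$, gives $h_N\le\frac2N\sum_{n=1}^Nh_n$. This proves (\ref{flat}).

Since $J$ decreases to $0$, we have $J(n)=\sum_{N\ge n}a_N$ with $a_N:=J(N)-J(N+1)\ge0$. Multiply (\ref{flat}) by $a_N$, sum over $N$, and use $N\min\{m,N\}\ge\sum_{n=1}^N\min\{n,m\}$. This yields
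\begin{equation}\label{e2}
H(\si)\ge\frac14\sum_{i=1}^r\Phi(m_i)\ge\frac14\sum_{i=1}^rm_iT(m_i).
\end{equation}
Adding $1-\delta$ times (\ref{e1}) and $\delta$ times (\ref{e2}) gives
\[H(\si)\ge(1-\delta)\sum_{i=1}^r\Big(S(m_i)+\frac{\delta m_i}4T(m_i)\Big).\]
The claim follows because $\Phi(m')\le S(m)+m'T(m)$ for all $m,m'\in\N_0$.
\end{proof}

Next we single out the part of a configuration which is responsible for the color at the origin. Fix $\delta\in(0,1)$ and put
\[\ell_k:=\exp\big(M(1+\delta)^k\big),\qquad s_k:=\ell_{k+1}/5,\qquad k\ge0.\]
Here $M=M(\delta)>0$ is chosen so large that
\begin{equation}\label{eta}
\sum_{k\ge0}\frac{\ell_k}{s_k}=5\sum_{k\ge0}\ell_k^{-\delta}\le\frac\delta4.
\end{equation}
In particular, $\ell_k\le s_k$.

The {\em $s$-groups} of a finite subset of $\R$ are the pieces into which it is cut by its gaps of size greater than $s$. A set $F\subset\Gamma(\si)$ is {\em neutral} if its charges add up to $0$ in $\Z/q\Z$. In this case $\si^F$ denotes the configuration which has exactly the walls $F$, with the same charges. It is supported in the {\em hull} $[\min F,\max F]$, and $\si-\si^F$ has the walls $\Gamma(\si)\setminus F$.

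A {\em $k$-island} of $\si$ is an $s_k$-group of $\Gamma(\si)\cup\{0\}$ which does not contain $0$, is neutral, and has diameter at most $\ell_k$. A configuration is {\em irreducible} if it has no $k$-island for any $k\ge0$.

Put $\si^{(0)}:=\si$ and obtain $\si^{(k+1)}$ from $\si^{(k)}$ by deleting the walls of all $k$-islands of $\si^{(k)}$. This sequence is eventually constant. We call its limit the {\em core} of $\si$.

\begin{lemma}\label{core}
The core $\xi$ of $\si$ is irreducible and satisfies $\xi_0=\si_0$ and
\[H(\si)-H(\si-\xi)\ge(1-\delta)H(\xi).\]
\end{lemma}
\begin{proof}
An island deleted in step $k$ is at distance greater than $s_k$ from $0$, from $\Gamma(\xi)$, and from the other islands deleted in that step. Its diameter is at most $\ell_k\le s_k$, so its hull contains neither $0$ nor a wall of $\xi$. The configuration $\tau:=\si-\xi$ is the sum of $\si^F$ over all deleted islands $F$. Its support $B$ is therefore contained in the union of their hulls. In particular, $\xi_0=\si_0$.

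Suppose that $F$ is a $k$-island of $\xi$. Every wall of $\si^{(k)}$ outside $\Gamma(\xi)$ is deleted in some step $k'\ge k$, and is thus at distance greater than $s_{k'}\ge s_k$ from $F$. So $F$ is a $k$-island of $\si^{(k)}$ and was deleted in step $k$, which is absurd. Hence $\xi$ is irreducible.

We claim that for every $f\in\Gamma(\xi)$ and $j\in\N$,
\begin{equation}\label{sparse}
|B\cap(f,f+j)|\le\frac\delta4j\qquad\text{and}\qquad|B\cap(f-j,f)|\le\frac\delta4j.
\end{equation}
Consider the islands deleted in step $k$ whose hulls meet $(f,f+j)$. Their minima lie in $(f+s_k,f+j)$ and are more than $s_k$ apart. So there are at most $j/s_k$ of them, and each hull contains at most $\ell_k$ sites. Summing over $k$ and using (\ref{eta}) gives the first bound. The second is symmetric.

Now let $x<y$ and $\Delta_{xy}:=\won_{\{\si_x\ne\si_y\}}-\won_{\{\tau_x\ne\tau_y\}}$. If $\xi_x=\xi_y$ then $\Delta_{xy}=0$. If $\xi_x\ne\xi_y$ then
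\begin{equation}\label{del}
\Delta_{xy}\ge1-2\won_B(x)-2\won_B(y),
\end{equation}
since $\Delta_{xy}=1$ if $x,y\notin B$, and $\Delta_{xy}\ge-1$ in any case.

Let $I$ and $I'$ be runs of $\xi$ of different colors, with $I$ to the left of $I'$. Let $f$ be the wall at the right end of $I$, fix $y\in I'$, and put $x_j:=f+\frac12-j$. The numbers $v_j:=J(y-x_j)\won_I(x_j)$, $j\ge1$, decrease to $0$. By (\ref{sparse}),
\begin{align*}
\sum_{x\in I}J(y-x)\won_B(x)&=\sum_{j\ge1}(v_j-v_{j+1})\,|B\cap(f-j,f)|\\
&\le\frac\delta4\sum_{j\ge1}(v_j-v_{j+1})\,j=\frac\delta4\sum_{x\in I}J(y-x).
\end{align*}
The same bound holds for the sum of $J(y-x)\won_B(y)$ over $y\in I'$ when $x\in I$ is fixed. Together with (\ref{del}) this gives
\[\sum_{x\in I,\,y\in I'}J(y-x)\Delta_{xy}\ge(1-\delta)\sum_{x\in I,\,y\in I'}J(y-x).\]
Summation over all such pairs $I,I'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
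Clearly (K1) implies (K0).

\underline{(K0)$\Rightarrow$(CC):} By (\ref{fk}), $\theta_1(\beta,\kappa)>0$. Also $\theta_1(\beta,\kappa)<1$, since with positive probability no bond at $0$ is open. Theorem \ref{jump} gives $\beta\ga\ge\theta_1(\beta,\kappa)^{-2}>1$.

\underline{(CC)$\Rightarrow$(K1):} By (\ref{fk}) we may assume $q\ge2$. Replacing $J$ by $\beta J$ we may also assume $\beta=1$ and $\ga>1$. Choose $\ga'\in(1,\ga)$ and then $\delta\in(0,1)$ such that
\[\alpha:=\ga'\,\frac{(1-\delta)^3}{1+\delta}>1.\]
Islands and cores are defined with this $\delta$. The constants below do not depend on $\kappa$ or $L$. By (\ref{gam}), $\Phi(m)\ge\ga'\ln(m+1)-c_5$ for all $m\in\N_0$.

Let $\xi\ne0$ be irreducible, with $r$ walls and lifetimes $m_1,\dots,m_r$. Let $d_1,\dots,d_r\in\frac12\N$ be the successive gaps of $\Gamma(\xi)\cup\{0\}$. By Lemma \ref{energy} and then by Lemma \ref{entropy} from the appendix,
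\begin{equation}\label{ee}
(1-\delta)H(\xi)\ge(1-\delta)^2\ga'\sum_{i=1}^r\ln m_i-c_6r\ge\alpha\sum_{i=1}^r\ln(2d_i)-c_7r.
\end{equation}

Consider the map $\si\mapsto\si-\xi$ on the configurations with support in $[-L,L]$ and core $\xi$. It is injective. It removes $r$ walls and creates none, so the image is again supported in $[-L,L]$. The weight of $\si$ under $\mu_L$ is proportional to $\exp(-\kappa|\Gamma(\si)|-H(\si))$. Hence Lemma \ref{core} and (\ref{ee}) give
\[\mu_L[\text{the core of $\si$ is $\xi$}]\le e^{-\kappa r-(1-\delta)H(\xi)}\le e^{(c_7-\kappa)r}\prod_{i=1}^r(2d_i)^{-\alpha}.\]

If $\si_0\ne0$ then the core of $\si$ is nonzero, by Lemma \ref{core}, and so has $r\ge2$ walls. It is determined by the positive integers $2d_1,\dots,2d_r$, the rank of $0$ among the $r+1$ points of $\Gamma(\xi)\cup\{0\}$, and the $r$ charges. Consequently,
\[\mu_L[\si_0\ne0]\le\sum_{r\ge2}(r+1)\Big((q-1)\,e^{c_7-\kappa}\sum_{n\ge1}n^{-\alpha}\Big)^r.\]
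The right-hand side does not depend on $L$ and tends to $0$ as $\kappa\to\infty$. This is (K1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\underline{(RT)$\Leftrightarrow$(LG):} The series in (RT) equals $\sum_{n\ge1}e^{-\beta\Phi(n)}$. It converges if $\beta\ga>1$. Conversely, if it converges then $ne^{-\beta\Phi(n)}\to0$, because its terms are nonincreasing. This gives $\beta\ga\ge1$.

\underline{(PT)$\Rightarrow$(LG):} This follows from (K0)$\Rightarrow$(CC).

\underline{(LG)$\Rightarrow$(PT):} Choose $\beta_0$ with $\beta_0\ga>1$. By Theorem \ref{sharp} there is $\kappa$ with $\theta_q(\beta_0,\kappa)>0$. Since $\ga>0$ and $J$ is nonincreasing, $J(1)>0$. By (\ref{fk}), $\theta_q(\beta,0)>0$ for all $\beta\ge\beta_0+\kappa/J(1)$.

For the last assertion let $0<\ga<\infty$, so that $0<\beta_c<\infty$. The probability that $0$ is connected to the complement of $[-L,L]$ is continuous and nondecreasing in $\beta$. Its infimum over $L$ is $\theta_1(\beta,0)$, which is therefore right-continuous. Now let $\beta\searrow\beta_c$ in Theorem \ref{jump}.
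\end{proof}

\subsection{An application to step couplings}
Let $N_1<N_2<\dots$ be positive integers and let $(\rho_k)_{k\ge1}$ be positive and summable. Consider
\[J(n):=\sum_{k\ge1}\frac{\rho_k}{N_k}\won_{\{n\le N_k\}},\]
a superposition of mean-field interactions with ranges $N_k$ and strengths $\rho_k$. For $n\le N$ we have $\frac nN\min\{m,N\}\le\min\{n,m\}\le\min\{m,N\}$. Hence
\begin{equation}\label{step}
\frac12\sum_{k\ge1}\rho_k\min\{m,N_k\}\le\Phi(m)\le\sum_{k\ge1}\rho_k\min\{m,N_k\}.
\end{equation}

\begin{cor}\label{ex}
Let $q\in\N$.
\begin{enumerate}
\item[(a)] Let $N_k=2^{k^2}$ and $\rho_k=k^a/N_k$ with $a>0$. Then there is a phase transition iff $a\ge1$. For $a=1$ the percolation density is discontinuous.
\item[(b)] Let $\rho_k=2^{-k}$ and $N_k\ge4^k$. Then there is a phase transition, however fast $N_k$ grows.
\end{enumerate}
\end{cor}
\begin{proof}
(a) By (\ref{step}), $\Phi(N_k)$ is of order $k^{a+1}$. Both $\ln N_k$ and $\ln N_{k+1}$ are of order $k^2$, and $\Phi$ is nondecreasing. So $\ga=0$ for $a<1$, $0<\ga<\infty$ for $a=1$, and $\ga=\infty$ for $a>1$.

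(b) If $4^{k-1}<m\le4^k$ then $\Phi(m)\ge2^{-k-1}m\ge\sqrt m/4$ by (\ref{step}). So $\ga=\infty$.

In both cases the claim follows from Theorem \ref{main}.
\end{proof}

In (a) the sequence $n^2J(n)$ tends to $\infty$ along $n=N_k$ and to $0$ along $n=N_k+1$. Thus neither (\ref{old1}) nor (\ref{old2}) decides any of these cases.

Part (b) shows that $\Phi$ cannot be replaced in (\ref{gam}) by the truncated first moment $S$ used in \cite{Dys69b} and \cite{RT81}. Indeed, $S(m)\le N_k+1$ for $m=\lfloor\sqrt{N_{k+1}}\rfloor$. Hence $\liminf_mS(m)/\ln m=0$ if $N_{k+1}\ge e^{kN_k}$ for all $k$.

\section*{Appendix. Bounds for disjoint occurrence and for irreducible configurations}

The first bound is a form of the inequality of van den Berg and Kesten \cite{BK85}. We include their splitting argument in the version we need. Let $(A_o)_{o\in\mathcal O}$ be countably many increasing events in independent bond percolation, each depending on finitely many bonds. A finite set $U\subset\mathcal O$ {\em occurs disjointly} if there are pairwise disjoint sets $C_o$, $o\in U$, of open bonds such that $C_o$ being open forces $A_o$.

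\begin{lemma}{\bf (Disjoint occurrence)}\label{bk}
Let $(A_o')_{o\in\mathcal O}$ be independent events with $P[A'_o]=P[A_o]$. For every family $\mathcal U$ of finite subsets of $\mathcal O$,
\[P[\text{some $U\in\mathcal U$ occurs disjointly}]\le P\Big[\bigcup_{U\in\mathcal U}\bigcap_{o\in U}A_o'\Big].\]
\end{lemma}
\begin{proof}
By monotone convergence we may assume that $\mathcal U$ is finite. Then only finitely many bonds are involved. Let $\omega$ be the bond configuration and let $\omega^o$, $o\in\mathcal O$, be independent copies of it.

For a set $\mathcal B$ of bonds let $E_{\mathcal B}$ be the event that one can choose $U\in\mathcal U$ and sets $C_o$ forcing $A_o$, $o\in U$, with the following properties. The bonds of $C_o\cap\mathcal B$ are open in $\omega^o$, and the sets $C_o\setminus\mathcal B$ are pairwise disjoint and open in $\omega$. The two sides of the claim are $P[E_{\mathcal B}]$ for $\mathcal B=\emptyset$ and for $\mathcal B$ the set of all bonds involved. So it suffices to show that $P[E_{\mathcal B}]\le P[E_{\mathcal B\cup\{b\}}]$ for $b\notin\mathcal B$.

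Condition on all variables which are not attached to $b$. If there is an admissible choice which does not use $b$ then both events occur. If there is no admissible choice even when $b$ is open in $\omega$ then $E_{\mathcal B}$ does not occur. In the remaining case $E_{\mathcal B}$ occurs iff $b$ is open in $\omega$. Fix a choice which is admissible when $b$ is open. In this choice $b$ belongs to exactly one set $C_o$, so $E_{\mathcal B\cup\{b\}}$ occurs as soon as $b$ is open in $\omega^o$. Thus in each case the conditional probability does not decrease.
\end{proof}

The second bound compares the gaps of an irreducible configuration with its lifetimes. It does not involve $J$. We use the notation of Section \ref{mon}.

\begin{lemma}{\bf (Gaps and lifetimes)}\label{entropy}
There is a constant $c_8=c_8(\delta)$ with the following property. Let $\xi\ne0$ be irreducible with lifetimes $m_1,\dots,m_r$, and let $d_1,\dots,d_r$ be the gaps of $\Gamma^*:=\Gamma(\xi)\cup\{0\}$. Then
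\[\sum_{i=1}^r\ln(2d_i)\le c_8r+\frac{1+\delta}{1-\delta}\sum_{i=1}^r\ln m_i.\]
\end{lemma}
\begin{proof}
Let $n_k+1$ be the least number of parts in a partition of $\Gamma^*$ into sets of consecutive points, each of diameter at most $\ell_k$. Then $n_0\le r$, and $n_k=0$ for large $k$. Moreover, at most $n_k$ of the gaps exceed $\ell_k$. We claim that
\begin{equation}\label{half}
n_{k+1}\le\frac{n_k+O(s_k)}2\qquad\text{for all }k\ge0.
\end{equation}
Take a minimal partition at level $k$. Since $\ell_k\le s_k$, each part lies within one $s_k$-group of $\Gamma^*$. Call a part {\em isolated} if it is an entire $s_k$-group.

An isolated part which does not contain $0$ is not neutral, since otherwise it would be a $k$-island. The runs immediately to its left and right therefore have different colors. Both are longer than $s_k$, whereas the runs between them are not. So each such part accounts for its own color change among those counted by $O(s_k)$. Hence there are at most $1+O(s_k)$ isolated parts.

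Every other $s_k$-group consists of at least two parts. We merge these into consecutive pairs and triples, each of diameter at most $3\ell_k+2s_k\le\ell_{k+1}$. This at least halves the number of parts which are not isolated. Thus $n_{k+1}+1\le\frac12(n_k+1+1+O(s_k))$, which is (\ref{half}).

Put $v_k:=\ln(\ell_{k+1}/\ell_k)$, so that $v_{k+1}=(1+\delta)v_k$, and let $X:=\sum_kv_kn_k<\infty$. By (\ref{half}),
\[X\le v_0r+\frac{1+\delta}2\Big(X+\sum_{k\ge0}v_kO(s_k)\Big).\]
By (\ref{life}) and telescoping,
\[\sum_{k\ge0}v_kO(s_k)=\sum_{i=1}^r\ \sum_{k:\,\ell_{k+1}<5m_i}v_k\le\sum_{i=1}^r\ln(5m_i).\]
Therefore
\[X\le\frac{2v_0r}{1-\delta}+\frac{1+\delta}{1-\delta}\sum_{i=1}^r\ln(5m_i).\]
Finally, $\ln d_i\le\ln\ell_0+\sum_{k:\,\ell_k<d_i}v_k$. Summing over $i$ gives $\sum_i\ln(2d_i)\le r\ln(2\ell_0)+X$, and the lemma follows.
\end{proof}

\end{document}
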